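\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{notation}[theorem]{Notation}

\def\cc{{\mathbb C}}
\def\rr{{\mathbb R}}
\def\LL{{\cal L}}
\def\FF{{\cal F}}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ep{\varepsilon}
\def\la{\lambda}
\def\om{\omega}
\def\Om{\Omega}
\def\vp{\varphi}
\def\del{\partial}
\def\stb{,\ldots ,}
\def\noi{\noindent}

\begin{document}

\title{Translation invariant linear spaces of entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A {\it variety} is a closed, translation invariant linear space of entire
functions on $\cc^n$. It admits {\it spectral synthesis} if it is spanned by the
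exponential polynomials it contains. By a theorem of L. Schwartz this is always
so if $n=1$. We consider varieties defined by systems of equations $f(\del )u=0$
of infinite order, and determine for $n=2$ the exact growth of the symbols $f$ at
which Schwartz's theorem breaks down.

We prove that spectral synthesis holds for every system in two variables whose
symbols satisfy $\log^+ |f(z)|=O(\log^2 |z|)$. No lower bound on the symbols and
no condition on their zeros is needed.

Any faster growth allows counterexamples. More generally, let $n\ge 2$ and
$\om (r)/(\log r)^{n/(n-1)}\to \infty$. We construct $n+1$ symbols bounded by
$e^{\om (|z|)}$ such that the corresponding system has a nonzero entire solution
of order $1$, but no exponential solution.
\end{abstract}

\section{Introduction and main results}

Let $H(\cc^n )$ be the space of entire functions of $n$ variables, with the
topology of locally uniform convergence. By a {\it variety} we mean a closed and
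translation invariant linear subspace of $H(\cc^n )$. The simplest varieties come
from polynomials. Following Kiss and Laczkovich \cite{KL}, we call a translation
invariant linear space of polynomials a {\it submodule}. They described the
submodules in two variables and showed, answering a question of Sz\'ekelyhidi,
that the variety generated by a submodule may contain further polynomials.

We study the passage in the opposite direction, from varieties to submodules.
Put $e_\la (x)=e^{\la \cdot x}$. A variety $V$ determines the submodules
$$M_\la (V)=\{ P\in \cc [x_1 \stb x_n ]\colon Pe_\la \in V\} \qquad
(\la \in \cc^n ),$$
and the basic question of the subject is whether they determine $V$. We say that
{\it spectral synthesis} holds in $V$ if the sets $M_\la (V)e_\la$ span a dense
subspace of $V$. The weaker property of {\it spectral analysis} only requires
that a nonzero variety should contain some exponential $e_\la$.

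Every variety is the solution space of a system
\begin{equation}\label{e1}
f(\del )u=0 \qquad (f\in \FF ),
\end{equation}
where the {\it symbols} $f\in \FF$ are entire functions of exponential type.
Schwartz \cite{S} proved that spectral synthesis holds in every variety if $n=1$.
In several variables it holds for a single equation (Ehrenpreis and Malgrange, see
\cite{M}), for systems with polynomial symbols (see \cite{E}), and for systems
that are slowly decreasing in the sense of Berenstein and Taylor \cite{BT}. The
last condition is a quantitative lower bound on the symbols. The general problem
is equivalent to the local description of closed ideals of entire functions; see
\cite{K}. For smooth functions on $\rr^n$, $n\ge 2$, Gurevich \cite{G} showed that
both synthesis and analysis can fail. We have not found the case of $H(\cc^n )$
settled in the literature.

Our question is how far one can go beyond polynomial symbols when nothing but an
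upper bound is assumed. In two variables we give a complete answer. The positive
part is the following (Theorem \ref{t1}).

\medskip
{\it If $n=2$ and $\log^+ |f(z)|=O(\log^2 |z|)$ for every $f\in \FF$, then every
entire solution of \eqref{e1} is a limit of exponential polynomial solutions.}
\medskip

Here $\FF$ may be infinite, and the constant in the bound may depend on $f$. The
case $n=2$ of the next result (Theorem \ref{t2}) shows that the growth condition
cannot be relaxed.

\medskip
{\it If $n\ge 2$ and $\om (r)/(\log r)^{n/(n-1)}\to \infty$, then there are entire
functions $f_0 \stb f_n$ without common zeros such that
$|f_j (z)|\le e^{\om (|z|)}$, and the system $f_j (\del )u=0$ $(j=0\stb n)$ has a
nonzero entire solution of order $1$.}
\medskip

Thus spectral analysis fails in $H(\cc^n )$ for every $n\ge 2$, already for
symbols of order zero. For $n\ge 3$ we do not know whether the exponent $n/(n-1)$
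is the best possible.

The exponent $2$ comes from potential theory. The zero curve of a function with
$\log^+ |f|=O(\log^2 |z|)$ is parabolic, and a quantitative form of this fact gives
a Liouville theorem on the curve (Section 3). In Section 4 we combine it with the
$L^2$ theorems of H\"ormander and of Ohsawa and Takegoshi \cite{OT}.

For the counterexample we construct in Section 5 polynomial automorphisms of slow
growth which are close to the identity, and which turn a line into a curve of
very high degree. They are compositions of shift-like maps, as studied in
\cite{BP}. In Section 6 we use these curves to move a multiple common zero of the
symbols to infinity without losing the solutions. A related phenomenon is due to
Cornalba and Shiffman \cite{CS}: slowly growing maps can have arbitrarily many
isolated zeros.

\section{Varieties and their annihilators}

This section collects standard facts.

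\begin{notation}
{\rm We denote by $E$ the algebra of entire functions of exponential type on
$\cc^n$. If $h=\sum h_\mu z^\mu \in E$ and $u\in H(\cc^n )$, then we put
$$h(\del )u=\sum h_\mu \del^\mu u \qquad \text{and} \qquad
\langle h,u\rangle =(h(\del )u)(0).$$
The variety of entire solutions of \eqref{e1} is denoted by $V(\FF )$.}
\end{notation}

The pairing identifies $E$ with the dual of $H(\cc^n )$, and
\begin{equation}\label{e2}
|\langle h,u\rangle |\le C(M,u)\cdot \sup_z |h(z)|e^{-M|z|}
\end{equation}
for every $M$. The operators $h(\del )$ are continuous, map every variety into
itself, and satisfy $(gh)(\del )=g(\del )h(\del )$. Hence, if $V$ is a variety, then
$$V^\perp =\{ h\in E\colon \langle h,u\rangle =0 \ (u\in V)\} =
\{ h\in E\colon h(\del )u=0 \ (u\in V)\}$$
is an ideal of $E$. Ideals of this form will be called {\it closed}. If
$J=V^\perp$ and $p\in E$, then $(J:p)=\{ h\in E\colon hp\in J\}$ is also closed,
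being the annihilator of the closure of $p(\del )V$.

We have $\langle h,Pe_\la \rangle =(P(\del )h)(\la )$ for every polynomial $P$.
Therefore $Pe_\la \in V(\FF )$ if and only if the functional
$h\mapsto (P(\del )h)(\la )$ vanishes on the ideal generated by $\FF$. In
particular, $M_\la (V(\FF ))\ne \{ 0\}$ exactly when $\la$ is a common zero of
$\FF$. Krull's intersection theorem shows that if $p\in E$ annihilates all
exponential polynomials in $V(\FF )$, then $p$ {\it belongs locally to} $\FF$. By
this we mean that, for every $\la$, the germ of $p$ at $\la$ lies in the ideal of
holomorphic germs generated by $\FF$. By the Hahn--Banach theorem, spectral
synthesis holds in $V(\FF )$ if every $p\in E$ belonging locally to $\FF$ lies in
$V(\FF )^\perp$.

\begin{notation}
{\rm We denote by $\LL$ the algebra of entire functions $f$ on $\cc^2$ for which
there is a $K$ such that $\log |f(z)|\le K\log^2 (2+|z|)$ everywhere.}
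\end{notation}

By Cauchy's estimates $\LL$ is closed under differentiation. We need three more
facts. The first two follow from Jensen's formula, and the third is the genus
zero case of Lelong's theorem on canonical potentials; see
\cite[Chapter 3]{LG}.

\begin{enumerate}[{\rm (A)}]
\item If $f$ and $g\ne 0$ both belong to $E$, or both to $\LL$, and $f/g$ is
entire, then $f/g$ belongs to the same algebra.
\item If $0\ne f\in \LL$, then the area of the zero divisor of $f$ in the ball
$|z|<r$, counted with multiplicities, is $O(r^2 \log r)$. In particular, the
multiplicity of $f$ at a point $z$ is $O((1+|z|)^3 )$.
\item Every nonnegative divisor in $\cc^2$ satisfying the area bound of (B) is the
zero divisor of a function in $\LL$.
\end{enumerate}

\section{A Liouville theorem on slowly growing curves}

Throughout this section $X$ is the normalization of an irreducible component of
the zero set of a nonconstant function $f\in \LL$. Functions on $\cc^2$ are
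regarded as functions on $X$, and $X$ carries the metric induced from $\cc^2$. We
fix a function $g\in \LL$ which is not identically zero on $X$, and put
$$\psi =\log |g|, \qquad \vp =(1+|z|^2 )^{1/2} .$$
Both functions are subharmonic on $X$.

\begin{lemma}\label{l1}
If $b$ is a continuous subharmonic function on $X$ such that
$0\le b\le \max (0,-\psi -\vp )$, then $b=0$.
\end{lemma}

\noi
{\it Proof.} Suppose $b\ne 0$. Multiplying $b$ by a constant, we arrange that the
supremum of $b/(-\psi )$ over the set $\{ b>0\}$ equals $1$. Then
\begin{equation}\label{e3}
-\psi >\vp \quad \text{and} \quad b\le -\psi \qquad \text{wherever } b>0.
\end{equation}
Fix $0<\ep <1/3$. Below, $C$ denotes constants depending only on $f$.

Let $U$ be a component of the nonempty open set where $b>0$ and
$b+(1-\ep )\psi >0$. On $\del U$ we have $\psi \le -1$ and $b+(1-\ep )\psi \ge 0$.
Hence $b>0$ there, and so $b+(1-\ep )\psi =0$ on $\del U$. By the maximum
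principle $U$ is not relatively compact. Thus, for arbitrarily large $s$, the set
$U$ contains a compact path on which the modulus of one of the coordinates, say
$|z_1 |$, has range $[s,s+1]$.

On this path $-\psi >s$. Divide it into the sets where $2^j \le -\psi \le 2^{j+1}$.
As $\sum_{j\ge 2} 2^{-j}<1$, we find a number $T=2^j \ge s/2$ and a compact set
$\Gamma \subset U$ such that
\begin{equation}\label{e4}
T\le -\psi \le 2T \ \text{ on } \Gamma , \quad \text{and} \quad
|z_1 |(\Gamma ) \text{ has length at least } 1/T.
\end{equation}

Put $\rho =\exp (T^{1/3})$. Since $g\in \LL$, we have $\psi <\ep T$ for
$|z|<2\rho$, if $s$ is large enough. On this part of $X$ the functions
$$D_0 =\ep T-\psi \qquad \text{and} \qquad D_1 =\ep T-\psi -b$$
are superharmonic, and they are positive by \eqref{e3}. Every positive
superharmonic function $D$ satisfies the logarithmic Caccioppoli inequality
$$\int \chi^2 |\nabla \log D|^2 \le 4\int |\nabla \chi |^2$$
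for compactly supported Lipschitz functions $\chi$; see \cite[Chapter 7]{HKM}.
Let $\chi =1$ for $|z|\le T^2$, let $\chi =0$ for $|z|\ge \rho$, and let $\chi$ be
linear in $\log \log |z|$ in between. For large $T$ we have
$\log \log \rho -\log \log T^2 \ge \frac14 \log T$. By (B), the part of $X$ where
$2^k \le |z|<2^{k+1}$ contributes at most $C/(k\log^2 T)$ to
$\int |\nabla \chi |^2$. Summing over $1\le k\le 2T^{1/3}$ we obtain
\begin{equation}\label{e5}
\int_{|z|\le T^2} \left( |\nabla \log D_0 |^2 +|\nabla \log D_1 |^2 \right)
\le \frac{C}{\log T} .
\end{equation}

Consider the continuous function
$$\sigma =\max \left( 0,\ \min \left( \log \frac{D_0}{D_1} ,\
\log \frac{T^2}{D_0} \right) \right) ,$$
which is zero near the zeros of $g$. At a point with $|z|\ge T^2$ either $b=0$,
and then $D_0 =D_1$, or $b>0$, and then $D_0 >T^2$ by \eqref{e3}. So $\sigma$
vanishes for $|z|\ge T^2$, and we extend it by zero to $X$. By \eqref{e5} its
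Dirichlet integral is at most $C/\log T$. On $\Gamma$ we have
$T\le D_0 \le 3T$ and $D_1 \le \ep T-\ep \psi \le 3\ep T$. Thus, if $T$ is large,
$$\sigma \ge m:=\log \frac{1}{3\ep} \qquad \text{on } \Gamma .$$

Now we project to the plane. The function $z_1$ is nonconstant on $X$. Let
$\sigma^* (\zeta )$ be the maximum of $\sigma$ on the fibre $z_1 =\zeta$, and put
$\sigma^* (\zeta )=0$ if the fibre is empty. Then $\sigma^*$ is continuous and
vanishes for $|\zeta |\ge T^2$. Outside a finite set, $\sigma^*$ is locally the
maximum of $0$ and of the values of $\sigma$ on finitely many distinct sheets. By
conformal invariance, $\int |\nabla \sigma^* |^2 \le C/\log T$.

The logarithmic capacity of $z_1 (\Gamma )$ is at least $1/(4T)$. Indeed,
capacity does not increase under the contraction $\zeta \mapsto |\zeta |$, and
the capacity of a compact subset of a line is at least a quarter of its length
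\cite[Section 5.3]{R}. Let $\mu$ be the equilibrium measure of $z_1 (\Gamma )$.
The Green function of the disc $|\zeta |<2T^2$ is at most
$\log (4T^2 /|\zeta -\zeta '|)$, so the Green energy of $\mu$ is at most
$\log (16T^3 )$. The Cauchy--Schwarz inequality for the energy gives
$$m^2 \le \left( \int \sigma^* \, d\mu \right)^2 \le
\frac{\log (16T^3 )}{2\pi} \int |\nabla \sigma^* |^2 \le C.$$
This is false if $\ep$ is small enough. \hfill $\square$

\begin{corollary}\label{c1}
For every $R>0$ there is a subharmonic function $v$ on $X$ such that
$v\le \max (0,\psi +\vp )$ everywhere, $v\ge -1$ for $|z|\le R$, and
$v=\psi +\vp$ outside a compact set.
\end{corollary}

\noi
{\it Proof.} Put $\psi_1 =\psi +\vp$ and $\Om =\{ \psi_1 <0\}$. Choose radii
$t_k \uparrow \infty$ such that $g$ has no zero on $X\cap \{ |z|=t_k \}$, and put
$\Om_k =\Om \cap \{ |z|<t_k \}$. The set $\Om_k$ is regular for the Dirichlet
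problem, since $\max (\psi_1 ,|z|-t_k )$ is a barrier. Let $v_k$ be harmonic in
$\Om_k$ with boundary values $\psi_1$, and let $v_k =\psi_1$ outside $\Om_k$.

The functions $v_k$ are subharmonic and increase with $k$. In $\Om$ they converge
to a harmonic function $v_\infty$ with $\psi_1 \le v_\infty \le 0$. Put
$b=-v_\infty$ in $\Om$ and $b=0$ elsewhere. Then $b$ is continuous and subharmonic,
and $b=0$ by Lemma \ref{l1}. Thus $v_k \to \max (0,\psi_1 )$. The convergence is
locally uniform by Dini's theorem, so we can take $v=v_k$ with a large $k$.
\hfill $\square$

\section{Spectral synthesis for slowly growing symbols}

In this section $n=2$.

\begin{theorem}\label{t1}
Spectral synthesis holds in $V(\FF )$ for every $\FF \subset \LL$.
\end{theorem}

We use the extension theorem of Ohsawa and Takegoshi \cite{OT} in the following
form. {\it Let $f$ be an entire function on $\cc^2$ without multiple factors, let
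$Z$ be the regular part of its zero set, and let $\Psi$ be a smooth
plurisubharmonic function on $\cc^2$. For every holomorphic $1$-form $\al$ on $Z$
for which the right hand side below is finite, there is an entire function $h$
such that $h\, dz_1 \wedge dz_2 =\al \wedge df$ on $Z$, and}
\begin{equation}\label{e6}
\int_{\cc^2} \frac{|h|^2 e^{-\Psi}}{(1+|f|^2 )^2} \le
C\int_Z i\al \wedge \overline \al \, e^{-\Psi} .
\end{equation}

Let us call a closed ideal $J$ {\it admissible} if its elements have no common
zero, and the common zeros of $J\cap \LL$ form a discrete set. We shall see that
the only admissible ideal is $E$.

\begin{lemma}\label{l2}
Let $J$ be admissible, and let $f\in J\cap \LL$ be nonconstant and without multiple
factors. If $h\in E$ and $|h|\le K(1+|z|)^3 |df|$ on the zero set of $f$, then
$h\in J$.
\end{lemma}

\noi
{\it Proof.} Let $Z$ be as above. For a $(1,0)$-form $\al$ on $Z$ put
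$\| \al \|_M^2 =\int_Z i\al \wedge \overline \al \, e^{-M\vp}$. If $\al$ is
holomorphic and $\| \al \|_M <\infty$ for some $M\ge 1$, then \eqref{e6} and the
mean value inequality give a function $h_\al \in E$ such that
$$h_\al \, dz_1 \wedge dz_2 =\al \wedge df \ \text{ on } Z, \qquad
|h_\al (z)|\le C_M \| \al \|_M \, e^{M|z|} .$$
By (A), the first relation determines $h_\al$ modulo $fE\subset J$. Let ${\cal N}$
be the linear space of those $\al$ for which $h_\al \in J$. By \eqref{e2},
${\cal N}$ is closed under convergence in each of the norms $\| \cdot \|_M$.

The given function $h$ corresponds to a form $\al$ whose pointwise length is
$O((1+|z|)^3 )$, and so $\| \al \|_1 <\infty$ by (B). We have to show that
$\al \in {\cal N}$. The form $\al$ is the sum, in the norm $\| \cdot \|_1$, of its
restrictions to the components of $Z$. So we may assume that $\al$ vanishes on
all components but one. Let $X$ be the normalization of the closure of this
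component, and choose $g\in J\cap \LL$ which is not identically zero on $X$.

Let $R\ge 1$, and let $v$ be given by Corollary \ref{c1} for the radius $2R$. Take
a smooth function $0\le \chi \le 1$ which equals $1$ for $|z|\le R$, vanishes for
$|z|\ge 2R$, and satisfies $|\nabla \chi |\le 2/R$. The Levi form of $\vp$ is at
least $1/(4\vp )$ times the Euclidean metric. We apply H\"ormander's $L^2$ theorem
\cite[Chapter VIII]{D} on our component, which is an open Riemann surface, with
the weight $2v+\vp$. It gives a $(1,0)$-form $w$ such that
$\overline \del w=\overline \del \chi \wedge \al$ and
$$\int iw\wedge \overline w\, e^{-2v-\vp} \le
C\int \vp \, |\nabla \chi |^2 \, i\al \wedge \overline \al \, e^{-2v-\vp} \le
\frac{C}{R} \| \al \|_1^2 .$$
The form $\al_R =\chi \al -w$ is holomorphic. It is locally square integrable on
$X$, so it extends holomorphically to $X$. As $v\le 2\vp +C$ with $C$ independent
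of $R$, we have $\| \al_R -\al \|_5 \to 0$ as $R\to \infty$. Thus it is enough to
prove $\al_R \in {\cal N}$.

Outside a compact set we have $e^{-2v-\vp}=|g|^{-2} e^{-3\vp}$. Therefore
$\al_R /g$ has only finitely many poles on $X$, and it is square integrable with
the weight $e^{-3\vp}$ outside a compact set. Since $J$ has no common zero, there
is a $k\in J$ which equals $1$ at all these poles. If $N$ and $M$ are large, then
$\be =(1-k)^N \al_R /g$ is holomorphic on $X$ and $\| \be \|_M <\infty$. Then
$$(1-k)^N h_{\al_R} -gh_\be \in fE.$$
As $f,g,k\in J$, we obtain $h_{\al_R} \in J$. \hfill $\square$

\begin{lemma}\label{l3}
If $J$ is admissible, then $J=E$.
\end{lemma}

\noi
{\it Proof.} First we show that $J\cap \LL$ is closed under differentiation. Let
$f\in J\cap \LL$ be nonconstant. By (A)--(C) we can write $f=f_0 f_1$, where
$f_0 ,f_1 \in \LL$, and $f_0$ has the same zero set as $f$ but no multiple factors.
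The ideal $(J:f_1 )$ contains $J$, so it is admissible, and it contains $f_0$.
The function $h=(\del_j f)/f_1$ is entire, and belongs to $E$ by (A). On a
component of the zero set along which $f$ has multiplicity $m$ we have
$h=m\, \del_j f_0$. By (B) and Lemma \ref{l2}, $h\in (J:f_1 )$. This means that
$\del_j f\in J$.

Suppose $J=V^\perp$ with $V\ne \{ 0\}$. Fix $0\ne f\in J\cap \LL$, and let $V_0$ be
the variety defined by $f$ and all its derivatives. Then $V\subset V_0$. The
identity
$$h(\del )(x_j u)=x_j \, h(\del )u+(\del_j h)(\del )u$$
shows that $V_0$ is a closed ideal of the ring $H(\cc^2 )$. Being nonzero and
translation invariant, $V_0$ has no common zero. By Cartan's theorem on closed
ideals, $V_0 =H(\cc^2 )$. This contradicts $f\ne 0$. \hfill $\square$

\medskip
\noi
{\it Proof of Theorem \ref{t1}.} We may assume that $\FF$ has a nonzero element.
Let $p\in E$ belong locally to $\FF$. We have to show that $p\in V(\FF )^\perp$.

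By (B) and (C), the greatest common divisor of the zero divisors of the elements
of $\FF$ is the divisor of some $d\in \LL$. By (A) we have $p_1 =p/d\in E$ and
$\FF_1 =\{ f/d\colon f\in \FF \} \subset \LL$. The common zeros of $\FF_1$ form a
discrete set, and $p_1$ belongs locally to $\FF_1$. Since
$d(\del )V(\FF )\subset V(\FF_1 )$, it is enough to prove that the closed ideal
$J=(V(\FF_1 )^\perp :p_1 )$ equals $E$. We have $\FF_1 \subset J$. So, by Lemma
\ref{l3}, we only have to check that $J$ has no common zero.

Let $\la \in \cc^2$, let $I$ be the ideal of $E$ generated by $\FF_1$, and let
$\mathfrak m$ be the ideal of functions in $E$ vanishing at $\la$. It is generated
by $z_1 -\la_1$ and $z_2 -\la_2$. By the local Nullstellensatz and Taylor's
formula there is an $N$ such that
$$\mathfrak m^N \subset I+\mathfrak m^{N+1} \qquad \text{and} \qquad
p_1 \in I+\mathfrak m^N .$$
Nakayama's lemma, applied to the finitely generated module
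$(I+\mathfrak m^N )/I$, gives an $s\in E$ with $s(\la )=1$ and
$s\mathfrak m^N \subset I$. Then $sp_1 \in I$, and thus $s\in J$.
\hfill $\square$

\section{Polynomial automorphisms close to the identity}

From now on $n\ge 2$ is arbitrary, and $\kappa =n/(n-1)$.

\begin{definition}
{\rm A sequence of polynomials $P_\nu$ converges} tamely {\rm if it converges
locally uniformly, and there is a $K$ such that
$\log |P_\nu (z)|\le K\log^\kappa (2+|z|)$ for every $\nu$ and $z$.}
\end{definition}

Tame convergence is preserved by sums and products, and by a fixed polynomial
change of coordinates. The point of the next lemma is (iii): along the curve
$Y_2 =\ldots =Y_n =0$, a very high power of the parameter is represented by a small
polynomial of slow growth.

\begin{lemma}\label{l4}
Let $a,q$ be positive integers, and let $\ep ,R>0$. Let $\nu$ run through the
positive multiples of $n$, and put
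$$A=2^\nu -1, \qquad r=e^{\nu /(2q)} , \qquad \de =r^{-(1+\ep )A} .$$
Then there are polynomial automorphisms $y\mapsto Y=(Y_1 \stb Y_n )$ of $\cc^n$
and polynomials $Q(y)$, depending on $\nu$, with the following properties.
\begin{enumerate}[{\rm (i)}]
\item If $\max_i |Y_i |\le s\le r$, then $\max_i |y_i -Y_i |\le s^2 /r$.
\item $Y_i \to y_i$ and $Q\to 0$ tamely as $\nu \to \infty$.
\item $Q-\de (Y_1 -R)^A$ belongs to the ideal $(Y_2 \stb Y_n )^{a+1}$.
\end{enumerate}
\end{lemma}

\noi
{\it Proof.} Put $\eta =\ep /(4q)$ and $c_j =2^{-j} e^{-\eta 2^j} /(4r)$. Consider
variables $w_{2-n} \stb w_{\nu +1}$ subject to the relations
\begin{equation}\label{e7}
w_{j+1} =w_{j+1-n} +c_j w_j^2 \qquad (j=1\stb \nu ).
\end{equation}
Any $n$ consecutive variables determine all the others as polynomials. We put
$$y_i =w_{\nu +2-i} , \qquad Y_i =w_{2-i} \qquad (i=1\stb n).$$
Then $y\mapsto Y$ is a polynomial automorphism. Since $n$ divides $\nu$, the
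difference $y_i -Y_i$ is a sum of distinct terms $c_j w_j^2$. If
$\max |Y_i |\le s\le r$, then induction on $j$ gives $|w_j |\le 2s$, because
$\sum c_j (2s)^2 \le s^2 /r\le s$. This proves (i).

Next we estimate the $w_j$ as functions of $y$. Below, $K$ denotes constants
independent of $\nu$ and $s$. Suppose $\max |y_i |\le s$, where $s\ge 2$, and let
$m$ be the least positive integer with $\eta 2^m \ge \log s$. Then
$2^m \le K\log s$, and $c_j \le 2^{-j} /(4s)$ for $j\ge m$. Using \eqref{e7}
backwards we find, as above, that $|w_j |\le 2s$ for all $j\ge m+1-n$. Fewer than
$m$ variables remain. Those which are not among the $y_i$ satisfy
$$|w_j |\le |w_{j+n} |+|w_{j+n-1} |^2 .$$
So the quantity $\log (2\max (2s,|w_j |,|w_{j+1} |,\ldots ))$ is at most doubled
when $j$ decreases by $n-1$. Hence the sum of $\log^+ |w_j |$ over the remaining
variables is at most $K2^{m/(n-1)} \log s\le K\log^\kappa s$. By Young's inequality
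$\nu \log (2s)\le \nu^n +\log^\kappa (2s)$, and we obtain
\begin{equation}\label{e8}
\log^+ |Y_i |\le K\log^\kappa s, \qquad
\sum_{j=1}^\nu \log^+ |w_j |\le \nu^n +K\log^\kappa s .
\end{equation}
The proof of (i), run backwards, gives $|Y_i -y_i |\le s^2 /r$ if $s\le r$. Thus
$Y_i \to y_i$ tamely.

To construct $Q$, we start with the polynomial $(w_1 -R)^A$ and apply the
substitutions
\begin{equation}\label{e9}
w_j^2 \ \longrightarrow \ c_j^{-1} (w_{j+1} -w_{j+1-n} ) \qquad (j=1\stb \nu -1)
\end{equation}
to its monomials as long as possible. The process stops, since each substitution
lowers the degree. Give $w_j$ the weight $2^{j-1}$ for $j\ge 1$, and the weight $0$
for $j\le 0$. The substitutions do not increase the weight of a monomial, so it
stays below $2^\nu$. Therefore each of $w_1 \stb w_\nu$ has exponent at most $1$ in
the final expression.

We estimate its coefficients. Put $\la_j =1$ for $j\le 0$, and
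$$\la_j =16r\cdot 2^j \exp \left( \eta 2^{j-1} (\nu +1-j)\right) \qquad
(j=1\stb \nu ).$$
This sequence is nondecreasing, and $\la_j^2 =2\la_{j+1} /c_j$ for $1\le j<\nu$.
Consequently, \eqref{e9} does not increase the norm
$\| \sum a_\mu w^\mu \| =\sum |a_\mu |\la^\mu$. Thus the sum of the absolute values
of the coefficients of the final expression is at most $(\la_1 +R)^A$. As
$\la_1 =32r^{1+\ep /2}$, we have $\de (\la_1 +R)^A \le e^{-A}$ for large $\nu$.

Delete from the final expression the monomials whose total degree in
$w_{2-n} \stb w_0$ exceeds $a$, multiply the rest by $\de$, and call the result
$Q$. Then (iii) holds. By \eqref{e8} we have
$$\log |Q|\le -A+\nu^n +K\log^\kappa s \qquad (\max |y_i |\le s,\ s\ge 2)$$
for large $\nu$, and so $Q\to 0$ tamely. \hfill $\square$

\section{Construction of a variety which contains no exponential}

\begin{theorem}\label{t2}
Let $n\ge 2$, and let $\om \colon [0,\infty )\to [0,\infty )$ be a nondecreasing
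function such that $\om (r)/(\log r)^{n/(n-1)} \to \infty$ as $r\to \infty$. Then
there are entire functions $f_0 \stb f_n$ on $\cc^n$ without common zeros and an
entire function $u\ne 0$ of order $1$ such that
$$f_j \in E, \qquad |f_j (z)|\le e^{\om (|z|)} , \qquad f_j (\del )u=0 \qquad
(j=0\stb n).$$
In particular, the variety generated by $u$ contains no exponential.
\end{theorem}

We may assume that $\om (r)\le r$. For any function $W\ge 0$ on $[0,\infty )$ we
write $\| h\|_W =\sup_z |h(z)|e^{-W(|z|)}$. By the assumption on $\om$, tame
convergence implies convergence in the norm $\| \cdot \|_\om$, also after
multiplication by $|z|$.

\begin{notation}
{\rm Let a germ of a smooth curve be given at a point $p\ne 0$, and let $a\ge 1$.
The set $I$ of entire functions whose restriction to the curve vanishes at $p$ to
order at least $a$ will be called a} jet ideal {\rm of centre $p$ and length $a$.
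We put
$$\theta_W (I)=\sup \{ |h(0)|\colon h\in I,\ \| h\|_W \le 1\} .$$
An affine function $\ell$ is} adapted {\rm to $I$ if its restriction to the curve
has a simple zero at $p$, and $|\ell (z)-1|\le 2|z|/|p|$ for every $z$.}
\end{notation}

Adapted functions exist. Indeed, the linear forms $L$ with $L(p)=1$ and
$\| L\| <2/|p|$ span the dual of $\cc^n$, so one of them is nonzero on the tangent
of the curve, and we can take $\ell =1-L$.

If $\ell$ is adapted, we complete it to an affine coordinate system. The curve is
then a graph over $\ell$. Subtracting Taylor polynomials in $\ell$ from the other
coordinates, we get a polynomial automorphism $z\mapsto y$ such that $y_2 =\ell$,
and $h\in I$ if and only if $h$ vanishes to order at least $a$ at $y=0$ along the
$y_2$-axis. The polynomials in $I$ form the ideal
\begin{equation}\label{e10}
(y_1 ,\ y_2^a ,\ y_3 \stb y_n ).
\end{equation}

The next lemma moves the centre far away, while changing the given functions only
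slightly.

\begin{lemma}\label{l5}
Let $W\ge 0$ be continuous and bounded by a polynomial. Let $I$ be a jet ideal with
$\theta_W (I)<1/2$, let $\ell$ be adapted to $I$, and let $g_1 \stb g_k \in I$ be
polynomials. Then for every $\be >0$ there are a jet ideal $I'$ of centre $p'$, a
function $\ell '$ adapted to $I'$, and polynomials $g'_1 \stb g'_k \in I'$ such that
$$|p'|>1/\be , \qquad \theta_W (I')<1/2, \qquad
\| \ell 'g'_i -\ell g_i \|_\om <\be \quad (i=1\stb k).$$
\end{lemma}

\noi
{\it Proof.} Let $a$ be the length of $I$, and let $y$ be the coordinates of
\eqref{e10}. Choose $q$ such that $W(|z|)\le C(1+|y|)^q$, and put
$\ep =1/(4(a+1))$. Let $p_R$ be the point with $y=(R,0\stb 0)$. As
$|p_R |\to \infty$, we can fix $R>0$ such that
\begin{equation}\label{e11}
|p_R |>1/\be \qquad \text{and} \qquad
\frac{2}{|p_R |} \, \big\| \, |z|\cdot \ell g_i \big\|_\om <\be \quad (i=1\stb k).
\end{equation}
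We apply Lemma \ref{l4}, and suppress the index $\nu$. For $t\ne 0$ let $\ga (t)$
be the point at which
$$Y=(t,\ \xi (t),\ 0\stb 0), \qquad \text{where} \quad
\xi (t)=\frac{\de (t-R)^A}{t} .$$
This is a smooth curve. Let $I'$ be its jet ideal of centre $p'=\ga (R)$ and
length $(a+1)A$, and let $\ell '$ be adapted to $I'$. By (i) of Lemma \ref{l4} we
have $p'\to p_R$. We show that $I'$ has the required properties if $\nu$ is large.

Let $g$ be one of the $g_i$. By \eqref{e10} there are polynomials $P_j$ such that
$g=P_1 y_1 +P_2 y_2^a +\sum_{j\ge 3} P_j y_j$. We put
$$g'=P_1 (Y_1 Y_2 -Q)+P_2 Y_2^{a+1} +\sum_{j\ge 3} P_j Y_2 Y_j .$$
On the curve we have $Y_1 Y_2 =\de (Y_1 -R)^A$. By (iii) of Lemma \ref{l4},
$g'(\ga (t))$ is divisible by $\xi (t)^{a+1}$ near $t=R$, and thus $g'\in I'$. By
(ii) of Lemma \ref{l4}, $g'\to y_2 g=\ell g$ tamely. Since
$$\| \ell 'g'-\ell g\|_\om \le \| g'-\ell g\|_\om +
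\frac{2}{|p'|} \, \big\| \, |z|\cdot g'\big\|_\om ,$$
the left hand side is less than $\be$ for large $\nu$ by \eqref{e11}.

It remains to prove $\limsup_{\nu \to \infty} \theta_W (I')\le \theta_W (I)$. By
Montel's theorem it is enough to show the following. If $h_\nu \in I'$,
$\| h_\nu \|_W \le 1$, and $h_\nu \to h$ locally uniformly along a subsequence,
then $h\in I$.

Put $\tau =\de (-R)^A$. For large $\nu$ we have $|\tau |\le r^{-A}$. The function
$$F(t)=\frac{\tau}{t} \cdot \frac{h_\nu (\ga (t))}{\xi (t)^{a+1}}$$
is holomorphic for $t\ne 0$, because $h_\nu \in I'$. We estimate it on the two
boundary circles of the annulus $|\tau |\le |t|\le r$, assuming that $\nu$ is large.

If $|t|=r$, then $r/2\le |t-R|\le 2r$, and so $r^{-2\ep A} \le |\xi (t)|\le 1$. By
(i) of Lemma \ref{l4}, the $y$-coordinates of $\ga (t)$ are bounded by $2r$. As
$r^q =e^{\nu /2} =o(A)$, we have $W(|\ga (t)|)\le A$. By the choice of $\ep$,
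$$|F(t)|\le r^{-A} \cdot e^A \cdot r^{2\ep (a+1)A} =e^A r^{-A/2} \le 1.$$

Next we note that
$$\xi (\tau /\zeta )=\zeta \left( 1-\frac{\tau}{R\zeta} \right)^A \to \zeta$$
locally uniformly for $\zeta \ne 0$. Hence, again by (i) of Lemma \ref{l4},
$\ga (\tau /\zeta )$ converges locally uniformly to the point $\pi (\zeta )$ with
$y=(0,\zeta ,0\stb 0)$. Taking $|\zeta |=1$ we see that $|F|\le C$ for
$|t|=|\tau |$, where $C\ge 1$ does not depend on $\nu$.

By the maximum principle $|F|\le C$ on the whole annulus. Substituting
$t=\tau /\zeta$ and letting $\nu \to \infty$ we obtain
$$|h(\pi (\zeta ))|\le C|\zeta |^a \qquad (0<|\zeta |\le 1).$$
This means that $h\in I$. \hfill $\square$

\medskip
\noi
{\it Proof of Theorem \ref{t2}.} For $k=1,2,\ldots$ we construct a continuous,
polynomially bounded weight $W_k$, a jet ideal $I_k$ of centre $p_k$ and length
$a_k$, an adapted function $\ell_k$, and polynomials
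$G_{1,k} \stb G_{k,k} \in \ell_k I_k$ such that
$$|p_k |>2k, \qquad \theta_{W_k} (I_k )<1/2, \qquad G_{k,k} =\ell_k^{a_k +1} .$$
Note that then $G_{k,k}$ has no zero in the ball $|z|\le k$. Let $\mu_k >0$ be the
infimum of $|G_{k,k} (z)|e^{-\om (|z|)}$ over this ball.

Put $W_1 (r)=r^2$, and let $I_1$ be a jet ideal of the $z_1$-axis with centre
$(3,0\stb 0)$. By the Schwarz lemma $\theta_{W_1} (I_1 )<1/2$ if $a_1$ is large.

Suppose the objects of index $k$ have been defined. By Montel's theorem there is a
number $T_k >T_{k-1} +1$ (where $T_0 =0$) such that
\begin{equation}\label{e12}
\theta_W (I_k )<1/2 \quad \text{whenever } W=W_k \text{ on } [0,T_k ].
\end{equation}
Put $W_{k+1} (r)=W_k (r)+\max (0,r-T_k )^{k+2}$. Lemma \ref{l5}, applied with the
weight $W_{k+1}$, gives $I_{k+1}$, $\ell_{k+1}$ and $G_{1,k+1} \stb G_{k,k+1}$ with
the required properties, and such that
$$\| G_{i,k+1} -G_{i,k} \|_\om <2^{-k-1} \mu_i \qquad (i=1\stb k).$$
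We complete the step by putting $G_{k+1,k+1} =\ell_{k+1}^{a_{k+1} +1}$.

For each $i$ the sequence $G_{i,k}$ converges in the norm $\| \cdot \|_\om$ to an
entire function $G_i$, and $\| G_i -G_{i,i} \|_\om <\mu_i$. Thus $G_i$ has no zero
for $|z|\le i$, and the functions $G_i$ have no common zero. The weight
$W=\lim W_k$ is continuous, satisfies $W(0)=0$, and grows faster than any power of
$r$. By \eqref{e12}, $\theta_W (I_k )<1/2$ for every $k$.

Let $h=\sum h_i G_i$ be a finite sum with $h_i \in E$. The functions
$\sum h_i G_{i,k} \in I_k$ converge to $h$ in the norm $\| \cdot \|_W$. Therefore
$$|h(0)|\le \tfrac12 \| h\|_W .$$
As $\| 1\|_W =1$, the constant $1$ is not in the $\| \cdot \|_W$-closure of these
sums. By the Hahn--Banach theorem there is a bounded linear functional $\Lambda$
on the space of entire functions of finite $\| \cdot \|_W$-norm such that
$\Lambda (1)=1$, and $\Lambda (hG_i )=0$ for every $h\in E$ and every $i$. We put
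$$u(x)=\Lambda (e_x ), \qquad \text{where } e_x (z)=e^{x\cdot z} .$$
Then $u$ is entire, $u(0)=1$, and $(h(\del )u)(x)=\Lambda (he_x )$ for every
$h\in E$, since the Taylor series involved converge in $\| \cdot \|_W$. Moreover,
$$\log |u(x)|\le C+\sup_{r\ge 0} \, (|x|r-W(r)),$$
so the order of $u$ is at most $1$.

Let $B$ be the closed linear span of the functions $G_i$ in the norm
$\| \cdot \|_\om$. Then $B\subset E$, and $f(\del )u=0$ for every $f\in B$. No point
evaluation vanishes on $B$. So, by Baire's theorem, for every countable subset of
$\cc^n$ there is an $f\in B$ which has no zero in it. Take $0\ne f_0 \in B$. If
$f_0 \stb f_{j-1}$ have been chosen, pick a point in each irreducible component of
their common zero set, and let $f_j \in B$ be nonzero at all these points. The
dimension of the common zero set drops at each step, and so $f_0 \stb f_n$ have no
common zero. We normalize them so that $\| f_j \|_\om \le 1$.

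Finally, $u$ is not of exponential type, so its order is exactly $1$. Indeed,
otherwise $h(\del )u$ would be defined for every entire $h$, multiplicatively in
$h$. Writing $1=\sum h_j f_j$ with entire functions $h_j$, we would get $u=0$.
\hfill $\square$

\begin{remarks}
{\rm (i) The last paragraph of the proof applies to every system without common
zeros. Thus the order of the solution in Theorem \ref{t2} cannot be lowered.

\noi
(ii) Theorem \ref{t2} gives Gurevich's theorem on the failure of spectral analysis
on $\rr^n$, with a generating function that is entire. Take $\om (r)=r^{1/3}$. If
$\phi$ is a compactly supported function of Gevrey class $2$ on $\rr^n$, then
$f_j (\del )\phi$ is a test function, and $(f_j (\del )\phi )*u=0$. For every
$\la$ we can choose $j$ and $\phi$ such that $(f_j (\del )\phi )*e_\la \ne 0$. Hence
the closed linear span in $C(\rr^n )$ of the real translates of $u$ contains no
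exponential.

\noi
(iii) For $n=2$, Theorems \ref{t1} and \ref{t2} show that the critical growth is
$\exp (\log^2 |z|)$. For $n\ge 3$ we have proved only the negative half. The proof
of Theorem \ref{t1} uses that the zero set of one symbol is a curve of controlled
area, and by \cite{CS} there is no such control in higher codimension. We do not
know whether, for $n\ge 3$, spectral synthesis holds for all systems whose symbols
satisfy $\log^+ |f(z)|=O((\log |z|)^{n/(n-1)} )$.}
\end{remarks}

\end{document}
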